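\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbf s}
\renewcommand{\t}{\mathbf t}
\newcommand{\e}{\mathbf e}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\Ima}{Im}

\begin{document}

\title{Fillings and cobordisms of Seifert fibered contact three--manifolds via modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The correction terms of a rational homology three--sphere $Y$ define a vector bundle on a modular curve. From its Harder--Narasimhan filtration we extract a rational number $\mu(Y)$. This number extends the $d$--invariant of integral homology spheres, vanishes on lens spaces, and is monotone under all negative definite cobordisms. A small Seifert fibered $L$--space is symplectically fillable if and only if $\mu\geq 0$. We also use $\mu$ to show that symplectic cobordism orders a family of tight, not fillable Seifert fibered contact manifolds like an interval of rational numbers.
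\end{abstract}

\section{Introduction and statement of results}\label{s:intro}

Lisca and Stipsicz \cite{LS1} found Seifert fibered three--manifolds with arbitrarily many tight contact structures that have no symplectic filling. Their proof of non--fillability has two steps. Gauge theory forces a filling to be negative definite. The filling is then glued to a specially constructed definite four--manifold, and Donaldson's theorem gives a contradiction. The same scheme was later applied to surgeries on torus knots \cite{LS2}, and it led Lecuona and Lisca \cite{LL} to the list of all Seifert fibered manifolds without fillings.

The second step requires an auxiliary four--manifold, and it does not measure how far a manifold is from being fillable. For integral homology spheres both drawbacks disappear. By Elkies' theorem \cite{El} and the inequalities of Fr\o yshov \cite{Fr} and Ozsv\'ath--Szab\'o \cite{OSz1}, the single number $d(Y)$ cannot decrease along a negative definite cobordism. A rational homology sphere has instead one correction term $d(Y,\t)$ for each $\Spin^c$ structure $\t$. Lens spaces show that the maximum, the minimum and the mean of these terms all fail to be monotone. In this paper we construct a number that is.

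Following Wendl \cite{We}, write $(Y_1,\xi_1)\preccurlyeq(Y_2,\xi_2)$ if there is a connected strong symplectic cobordism with concave boundary $(Y_1,\xi_1)$ and convex boundary $(Y_2,\xi_2)$. A Seifert fibered manifold will be called \emph{small} if it has base $S^2$ and three singular fibers. Floer groups have $\Z/2\Z$ coefficients, and $T$ denotes the right--handed trefoil.

\begin{thm}\label{t:main}
There is an invariant $\mu(Y)\in\Q$ of oriented rational homology three--spheres, determined by the correction terms, with the following properties.
\begin{enumerate}
\item If an $L$--space $Y$ carries a weakly fillable contact structure, then $\mu(Y)\geq0$. For small Seifert fibered $L$--spaces the converse holds.
\item If $Y_1,Y_2$ are $L$--spaces, $(Y_1,\xi_1)\preccurlyeq(Y_2,\xi_2)$, and the contact Ozsv\'ath--Szab\'o invariant of $\xi_1$ is nonzero, then $\mu(Y_1)\leq\mu(Y_2)$.
\item For rational $r\in[2,4)$ the manifold $S^3_r(T)$ has $\mu=-1$. These manifolds carry tight, not fillable contact structures $\xi_r$ such that
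\[
(S^3_r(T),\xi_r)\preccurlyeq(S^3_s(T),\xi_s)\quad\text{if and only if}\quad r\leq s.
\]
\end{enumerate}
\end{thm}

The structures $\xi_r$ are due to Lisca and Stipsicz \cite{LS2}. By an argument of Hutchings, recorded in \cite[Section~1.1]{We}, they lie strictly between the overtwisted and the fillable structures for the relation $\preccurlyeq$. Part~(3) determines their positions relative to one another.

\subsection*{Definite cobordisms}

From now on three--manifolds are oriented rational homology spheres unless they have boundary. Write $Y_1\leq Y_2$ if there is a smooth connected cobordism $W$ from $Y_1$ to $Y_2$ with $b_2^+(W)=0$. Nothing is assumed about $H_1(W)$. Thus $S^3\leq Y$ means that $Y$ bounds a negative definite four--manifold.

Dehn surgery supplies examples. For a knot $K\subset S^3$ and rational numbers $0<r<s$, there is a negative definite cobordism from $S^3_r(K)$ to $S^3_s(K)$ consisting of $2$--handles \cite[Lemma~2.6]{OSt2}.

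\subsection*{Statement of results}

Our basic result lists the properties of $\mu$.

\begin{thm}\label{t:mu}
There is an invariant $\mu(Y)\in\Q$, depending only on the function $\t\mapsto d(Y,\t)$ on the $H^2(Y;\Z)$--torsor $\Spin^c(Y)$, such that:
\begin{enumerate}
\item[\rm(a)] $\mu(Y)=d(Y)$ if $Y$ is an integral homology sphere.
\item[\rm(b)] If $Y_1\leq Y_2$, then $\mu(Y_1)\leq\mu(Y_2)$.
\item[\rm(c)] $\mu(Y\#Y')\geq\mu(Y)+\mu(Y')$ and $\mu(Y)+\mu(-Y)\leq0$.
\item[\rm(d)] If $|H_1(Y)|$ is square--free, then $\mu(-Y)=-\mu(Y)$. Whenever this equality holds, $\mu(Y\#Y')=\mu(Y)+\mu(Y')$ for every $Y'$.
\item[\rm(e)] If $|H_1(Y)|$ is a prime $p$, then $|\mu(Y)-\overline d(Y)|\leq p/4$. Here $\overline d(Y)$ is the mean of $d(Y,\t)$ over the conjugacy classes of $\Spin^c$ structures.
\end{enumerate}
\end{thm}

In particular $\mu$ is a rational homology cobordism invariant. It vanishes on every manifold that bounds definite four--manifolds of both signs, such as a lens space. It is a homomorphism on the subgroup of the rational homology cobordism group generated by these manifolds and by those with $|H_1|$ square--free.

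The closest earlier results are two extensions of Elkies' theorem. Owens and Strle \cite{OSt1} bound from below the largest correction term of a manifold with a negative definite filling. Golla and Larson \cite{GL} bound the sum of the two correction terms when $|H_1|=2$. Parts~(b) and~(e) give a bound of the second kind, $\overline d\geq-p/4$, for every prime.

For $r_i\in(0,1)\cap\Q$, let $Y(e_0;r_1,r_2,r_3)$ be the result of $e_0$--surgery on an unknot and $(-1/r_i)$--surgeries on three of its meridians. By \cite[Theorem~1.3]{LL}, a small Seifert fibered manifold that bounds no Stein domain has the form
\begin{equation}\label{e:special}
Y(-1;r_1,r_2,r_3),\qquad r_1+r_2+r_3>1,\qquad r_i+r_j<1\quad(i\neq j).
\end{equation}
Lecuona and Lisca use Donaldson's theorem to rule out negative definite fillings of these manifolds. The invariant $\mu$ turns this into an estimate that adds up under connected sum.

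\begin{thm}\label{t:seifert}
If $Y$ is as in \eqref{e:special}, then $\mu(-Y)\geq1$, and hence $\mu(Y)\leq-1$. If $Y_1,\dots,Y_k$ are as in \eqref{e:special} and $\Sigma$ is an integral homology sphere with $d(\Sigma)<k$, then $Y_1\#\cdots\#Y_k\#\Sigma$ bounds no negative definite four--manifold.
\end{thm}

The invariant also obstructs cobordisms between manifolds on which it takes the same value.

\begin{thm}\label{t:strict}
Let $V$ be a negative definite cobordism from $Y$ to $Y'$ with $H_1(V;\Z)=0$. If $Y'\leq Y$, then $\mu(Y)=-\mu(-Y)$, and this number is an even integer.
\end{thm}

\begin{cor}\label{c:trefoil}
Let $K$ be a knot and let $0<r<s$ be rational. If $\mu(S^3_r(K))\notin2\Z$, then no smooth cobordism from $S^3_s(K)$ to $S^3_r(K)$ has $b_2^+=0$. This applies to $K=T$ and $2\leq r<4$, where $\mu(S^3_r(T))=-1$.
\end{cor}

The passage to contact structures uses the next statement, which is assembled from known results and constructions.

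\begin{prop}\label{p:contact}
\begin{enumerate}
\item[\rm(a)] Under the hypotheses of Theorem~\ref{t:main}(2), $Y_1\leq Y_2$.
\item[\rm(b)] For rational $r\geq2$ there are contact structures $\xi_r$ on $S^3_r(T)$, with nonzero contact invariant, such that $(S^3_r(T),\xi_r)\preccurlyeq(S^3_s(T),\xi_s)$ whenever $r\leq s$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A weak filling of an $L$--space has $b_2^+=0$ \cite[Theorem~1.4]{OSz2}, so a fillable $L$--space has $\mu\geq\mu(S^3)=0$. A small Seifert fibered $L$--space with $\mu\geq0$ is not of the form \eqref{e:special}, by Theorem~\ref{t:seifert}, and therefore bounds a Stein domain. This proves~(1).

Part~(2) follows from Proposition~\ref{p:contact}(a) and Theorem~\ref{t:mu}(b).

The manifolds in~(3) are $L$--spaces \cite[Proposition~4.1]{LS2}, and they have $\mu=-1$ by Corollary~\ref{c:trefoil}. The structures of Proposition~\ref{p:contact}(b) are tight because their invariants are nonzero, and they are not fillable by~(1). If $r<s$, a symplectic cobordism from $\xi_s$ to $\xi_r$ would give $S^3_s(T)\leq S^3_r(T)$, which Corollary~\ref{c:trefoil} excludes.
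\end{proof}

In Section~\ref{s:mu} we define $\mu$ and prove Theorem~\ref{t:mu}. Section~\ref{s:nonfill} contains the proof of Theorem~\ref{t:seifert}, and Section~\ref{s:cob} those of the remaining statements. Section~\ref{s:remarks} discusses an extension and the limits of the method.

\section{Proof of Theorem~\ref{t:mu}}\label{s:mu}

Elkies \cite{El} compares the theta series of a unimodular lattice with that of $\Z^n$, and reads off the shortest characteristic vectors from the behaviour at a cusp. For a lattice that is not unimodular the theta series is vector--valued. Vector--valued modular forms are sections of vector bundles on modular curves; see for instance \cite{CF}. We modify such a bundle at the cusps, using the correction terms, so that negative definite cobordisms induce holomorphic bundle maps.

\subsection*{Correction terms and the Weil representation}

The correction terms are invariant under conjugation, additive under connected sum, and change sign with the orientation. If $Z$ is a compact oriented four--manifold with boundary $Y$, and $\s\in\Spin^c(Z)$ restricts to $\t$, then by \cite[Theorems~1.2 and~9.6]{OSz1}
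\begin{align}
d(Y,\t)&\equiv\tfrac14\bigl(c_1(\s)^2-\operatorname{sign}(Z)\bigr)\pmod{2\Z},\label{e:cong}\\
d(Y,\t)&\geq\tfrac14\bigl(c_1(\s)^2+b_2(Z)\bigr)\quad\text{if }b_2^+(Z)=0.\label{e:ineq}
\end{align}
For $\alpha,\beta\in H^2(Z;\Z)$ put $\langle\alpha,\beta\rangle=-\alpha\cdot\beta\in\Q$ and $|\alpha|^2=\langle\alpha,\alpha\rangle$. We abbreviate $d(\t)=d(Y,\t)$ and $\e(a)=e^{2\pi ia}$.

Let $G=H^2(Y;\Z)$, and define $q_\t\colon G\to\Q/\Z$ by $q_\t(x)=\frac12(d(\t)-d(\t+x))$. By \eqref{e:cong},
\begin{equation}\label{e:q}
q_\t(\alpha|_Y)=\tfrac12\bigl(|\alpha|^2+\langle c_1(\s),\alpha\rangle\bigr).
\end{equation}
If $Z$ is simply connected, every $\t$ and every $x$ extends over $Z$. It follows that
\[
b(x,y)=q_\t(x+y)-q_\t(x)-q_\t(y)
\]
is independent of $\t$ and is, up to sign, the linking form. In particular it is nondegenerate. For any $Z$ we have $b(\alpha|_Y,\beta|_Y)=\langle\alpha,\beta\rangle$ mod $\Z$. Moreover $q_{\t+y}=q_\t+b(y,\cdot)$ and $q_{\bar\t}(x)=q_\t(-x)$. In view of \eqref{e:cong}, van der Blij's formula \cite{vdB} for the Gauss sum of a lattice reads
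\begin{equation}\label{e:gauss}
|G|^{-1/2}\sum_{x\in G}\e(q_\t(x))=e^{\pi id(\t)}.
\end{equation}

Let $\Ga_\theta\subset SL_2(\Z)$ be generated by
$S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and
$U=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$.
The defining relations are that $S^4=1$ and that $S^2$ is central. The quotient of the upper half--plane by $\Ga_\theta$ has orbifold Euler characteristic $-\frac12$. It has one cone point, at $\tau=i$, and two cusps, $\infty$ of width $2$ and $1$ of width $1$. Near the second cusp we use the coordinate $z$ given by $\tau=1-1/z$. The stabilizer of this cusp is generated by $S^2$ and $US$, and $US$ acts by $z\mapsto z-1$.

On the space $\C^G$ of functions on $G$ define
\[
(\rho(U)f)(x)=\e(b(x,x))f(x),\qquad
(\rho(S)f)(x)=|G|^{-1/2}\sum_y\e(-b(x,y))f(y).
\]
Since $(\rho(S)^2f)(x)=f(-x)$, this is a unitary representation of $\Ga_\theta$, a form of the Weil representation. For $\t\in\Spin^c(Y)$ set
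\[
\ell_\t(f)=|G|^{-1/2}\sum_x\e(-q_\t(x))f(x).
\]
By the orthogonality of characters, the $\ell_\t$ form an orthonormal basis of the dual of $\C^G$.

\begin{lem}\label{l:weil}
The image of $\rho$ is finite. Moreover $\ell_\t\circ\rho(S^2)=\ell_{\bar\t}$ and $\ell_\t\circ\rho(US)=e^{\pi id(\t)}\ell_\t$.
\end{lem}

\begin{proof}
Translations, multiplications by characters and the scalars $\e(k/|G|)$ generate a finite group. It acts irreducibly on $\C^G$ and is normalized by $\rho(S)$ and $\rho(U)$. By Schur's lemma the scalars have finite index in the image of $\rho$. The determinants of elements of the image are roots of unity of bounded order, so it contains only finitely many scalars.

The first identity is clear. For the second, note that $b(x,x)-q_\t(x)=q_\t(-x)$. After replacing $x$ by $-x$ we get
\[
\ell_\t(\rho(US)f)=\frac1{|G|}\sum_{x,y}\e\bigl(q_\t(x)+b(x,y)\bigr)f(y)
=\frac1{|G|}\sum_{x,y}\e\bigl(q_\t(x+y)-q_\t(y)\bigr)f(y).
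\]
Now apply \eqref{e:gauss}.
\end{proof}

\subsection*{The bundle and the invariant}

Choose an even integer $N_0\geq4$ with $N_0d(\t)/2\in\Z$ for all $\t$. Let $\Ga$ be a normal subgroup of finite index in $\Ga_\theta$, contained in $\ker\rho$ and in the principal congruence subgroup of level $N_0$. Let $X$ be the compact modular curve of $\Ga$, and let $m$ be the degree of $X\to X/\Ga_\theta$. Denote by $C$ and $D$ the sets of cusps of $X$ lying over $\infty$ and over $1$. Their widths $w$ and $N$ are multiples of $N_0$, and
\begin{equation}\label{e:degrees}
w|C|=2m,\qquad N|D|=m,\qquad \deg K_X(C+D)=m/2.
\end{equation}

Let $E_Y$ be the sheaf of meromorphic $\C^G$--valued functions $f$ on $X$ that are holomorphic away from $D$ and satisfy, at each point $\gamma\cdot1\in D$ of their domain ($\gamma\in\Ga_\theta$),
\begin{equation}\label{e:growth}
\ell_\t\Bigl(\rho(\gamma)^{-1}f\bigl(\gamma(1-1/z)\bigr)\Bigr)=O\bigl(e^{\pi d(\t)\Ima z}\bigr)
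\quad\text{as }\Ima z\to\infty,\text{ for all }\t.
\end{equation}
By Lemma~\ref{l:weil} the condition depends only on the point, and not on $\gamma$. In the local parameter $\e(z/N)$ it says that the $\t$--th coordinate has a pole of order at most $Nd(\t)/2$. Hence $E_Y$ is a vector bundle of rank $|G|$, and its fiber at any point outside $D$ is $\C^G$.

The group $\Ga_\theta/\Ga$ acts on $E_Y$ by $(\gamma f)(\tau)=\rho(\gamma)f(\gamma^{-1}\tau)$. If $(b_\t)$ is the basis dual to $(\ell_\t)$, then
\begin{equation}\label{e:frame}
\text{the functions }e^{-\pi id(\t)z}b_\t\text{ form a frame at the cusp }1,\text{ fixed by }US.
\end{equation}

When several manifolds are involved we use one group $\Ga$ for all of them. Additivity of the correction terms gives $E_{Y\#Y'}=E_Y\otimes E_{Y'}$. Reversing the orientation changes the signs of $d$, $q_\t$ and $b$, so it conjugates $\rho$ and the $\ell_\t$. The pairing $\sum_xf(x)g(x)$ therefore identifies $E_{-Y}$ equivariantly with $E_Y^*$.

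We normalize the slope of a bundle $E$ on $X$ by
\[
\slope(E)=\frac{2\deg E}{m\operatorname{rk}E}.
\]
Let $E^{\geq a}$, respectively $E^{>a}$, be the largest term of the Harder--Narasimhan filtration of $E$ all of whose semistable factors have slope $\geq a$, respectively $>a$. We use four standard facts about bundles on complex curves \cite[Sections~1.3, 3.1 and~3.2]{HL}.
\begin{enumerate}
\item[(H1)] A holomorphic map $E\to F$ sends $E^{\geq a}$ into $F^{\geq a}$.
\item[(H2)] $E^{\geq a}\otimes F^{\geq a'}\subset(E\otimes F)^{\geq a+a'}$.
\item[(H3)] $(E^*)^{\geq-a}$ is the annihilator of $E^{>a}$.
\item[(H4)] The filtration is compatible with pull--back by finite maps of curves.
\end{enumerate}
The filtration of $E_Y$ is canonical, hence invariant under $\Ga_\theta$.

\begin{defn}
Call $f\in\C^G$ \emph{positive} if all its values are nonnegative real numbers and $f(0)>0$. Define $\mu(Y)$ to be the largest $a$ such that the fiber of $E_Y^{\geq a}$ at the cusp $\infty$ contains a positive vector.
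\end{defn}

This number is the slope of one of the semistable factors of $E_Y$, so it is rational. Passing to a smaller group $\Ga$ replaces $E_Y$ by its pull--back and preserves normalized slopes. By (H4), $\mu(Y)$ is independent of $\Ga$.

\subsection*{Theta series}

Let $Z$ be a connected four--manifold with boundary $Y$ and $b_2^+(Z)=0$. Then $\La=H^2(Z,Y;\Z)/\mathrm{Tors}$ is a positive definite lattice for $\langle\cdot,\cdot\rangle$. Its rank is $n=b_2(Z)$ and its dual is $\La^*=H^2(Z;\Z)/\mathrm{Tors}$. Let $J\subset G$ be the image of $H^2(Z;\Z)$, and let $I\subset J$ be the image of the torsion subgroup.

The exact sequence of the pair gives $J/I\cong\La^*/\La$. It also identifies $G/J$ with the image of $H_1(Y)$ in $H_1(Z)$. By the universal coefficient theorem $I$ is dual to this image, so $|G|=|I|\,|J|$. Since $b(I,J)=0$, we conclude that
\begin{equation}\label{e:perp}
J=I^\perp,\qquad |G|=|I|^2\,|\La^*/\La|.
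\end{equation}

Let $\theta(\tau)=\sum_{j\in\Z}e^{\pi ij^2\tau}$, which has no zeros in the upper half--plane. Let $P$ be a homogeneous harmonic polynomial on $\La\otimes\R$ of degree $k\in\{0,2\}$. Define $\Theta_{Z,P}(\tau)\in\C^G$ to be zero outside $J$, and for $x\in J$ put
\[
\Theta_{Z,P}(\tau)(x)=\theta(\tau)^{-n}\sum_vP(v)\,e^{\pi i|v|^2\tau}.
\]
Here $v$ runs over the coset of $\La$ in $\La^*$ determined by $x$.

\begin{lem}\label{l:theta}
The function $\Theta=\Theta_{Z,P}$ satisfies
\[
\Theta(\tau+2)=\rho(U)\Theta(\tau),\qquad\Theta(-1/\tau)=\tau^k\rho(S)\Theta(\tau),
\]
and $z^{-k}\ell_\t(\Theta(1-1/z))=O(e^{\pi d(\t)\Ima z})$ as $\Ima z\to\infty$, for every $\t$.
\end{lem}

\begin{proof}
The first identity is immediate. Since $P$ is harmonic of even degree, the Fourier transform of $P(v)e^{-\pi i|v|^2/\tau}$ is $(\tau/i)^{n/2}\tau^kP(v)e^{\pi i|v|^2\tau}$. Poisson summation and \eqref{e:perp} give the second identity at points $x\in J$; the factor $(\tau/i)^{n/2}$ cancels against the one from $\theta^n$. At points $x\notin J=I^\perp$ both sides vanish, because $\Theta(\tau)$ is constant on cosets of $I$.

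For $x\in J$ and $y\in I$ we have $q_\t(x+y)=q_\t(x)+q_\t(y)$. So $\ell_\t(\Theta)=0$ unless $q_\t$ vanishes on $I$. Suppose that it does. Write $\t=\t_0+y$, where $\t_0$ extends over $Z$. By \eqref{e:q}, $q_{\t_0}$ also vanishes on $I$, hence $y\in I^\perp=J$. Thus $\t$ extends to some $\s\in\Spin^c(Z)$.

Let $c\in\La^*$ be the image of $c_1(\s)$. By \eqref{e:q}, $\ell_\t(\Theta(1-1/z))$ is a constant multiple of
\[
\theta(1-1/z)^{-n}\sum_{v\in\La^*}P(v)\,e^{-\pi i\langle c,v\rangle}e^{-\pi i|v|^2/z}.
\]
Applying Poisson summation to the sum and to $\theta$, we obtain a constant multiple of
\[
z^k\Bigl(\sum_{j\in\Z+\frac12}e^{\pi ij^2z}\Bigr)^{-n}\sum_{c'\in c+2\La}P(c'/2)\,e^{\pi i|c'|^2z/4}.
\]
Each $c'\in c+2\La$ comes from a $\Spin^c$ structure extending $\t$. So $(n-|c'|^2)/4\leq d(\t)$ by \eqref{e:ineq}, and the estimate follows.
\end{proof}

Let $\delta_0\in\C^G$ denote the characteristic function of $0$.

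\begin{cor}\label{c:map}
A connected cobordism $W$ from $Y_1$ to $Y_2$ with $b_2^+(W)=0$ induces a $\Ga_\theta$--equivariant holomorphic map $\Theta_W\colon E_{Y_1}\to E_{Y_2}$. The matrices $\Theta_W(i)$ and $\Theta_W(\infty)$ have nonnegative entries, and the $(0,0)$ entry of $\Theta_W(\infty)$ is $1$. If $H_1(W;\Z)=0$, then $\Theta_W(\infty)f=f(0)\delta_0$.
\end{cor}

\begin{proof}
Remove a neighborhood of an arc joining the two ends of $W$. This gives a manifold $Z$ with boundary $(-Y_1)\#Y_2$. As $\Ima\tau\to\infty$, the function $\Theta_{Z,1}$ tends to the characteristic function of $I$. By Lemma~\ref{l:theta} it is therefore an invariant holomorphic section of $E_{Y_1}^*\otimes E_{Y_2}$. Its entries are nonnegative on the imaginary axis. If $H_1(W;\Z)=0$, then $H^2(Z;\Z)$ has no torsion and $I=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mu}]
(a) If $G=0$, then $E_Y$ is a line bundle of degree $|D|Nd(Y)/2$. By \eqref{e:degrees} its slope is $d(Y)$.

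(b) The matrix $\Theta_W(\infty)$ sends positive vectors to positive vectors. Apply~(H1).

(c) A tensor product of positive vectors is positive, so the first inequality follows from~(H2). The manifold $Y\#(-Y)$ bounds a rational homology ball, so it has $\mu=0$ by~(a) and~(b). This gives the second inequality.

(d) If $|G|$ is square--free, then $b(x,x)\neq0$ for $x\neq0$. The fixed space of $\rho(U)$ is then spanned by $\delta_0$. Consequently a $\rho(U)$--invariant subspace of $\C^G$ either contains $\delta_0$ or consists of functions vanishing at $0$. The fiber of $E_Y^{>\mu(Y)}$ at $\infty$ is invariant and does not contain the positive vector $\delta_0$, so it is annihilated by $\delta_0$. By~(H3), $\mu(-Y)\geq-\mu(Y)$, and~(c) gives equality.

Whenever $\mu(-Y)=-\mu(Y)$, parts~(b) and~(c) give
\[
\mu(Y')=\mu\bigl((-Y)\#Y\#Y'\bigr)\geq-\mu(Y)+\mu(Y\#Y')\geq\mu(Y').
\]
This proves additivity.

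(e) The involution $\rho(S^2)$ splits $E_Y$ into an even part $F$ and an odd part. By the dichotomy used in~(d), $\mu(Y)$ is the largest $a$ for which $\delta_0$ lies in the fiber of $F^{\geq a}$ at $\infty$. So it is the slope of a semistable factor of $F$. Choosing one $\t$ in each conjugacy class gives coordinates $\ell_\t$ on the even functions. Hence $\slope(F)=\overline d(Y)$, and the rank $R$ of $F$ satisfies $R-1\leq p/2$.

The even functions form an irreducible representation of $\Ga_\theta$. Indeed, the characteristic functions of the sets $\{x,-x\}$ are eigenvectors of $\rho(U)$ with distinct eigenvalues. The operator $\rho(S)$ sends each of them to a function that is nonzero at $0$, and sends $\delta_0$ to a nonzero constant.

We now use a familiar argument about bundles with an irreducible connection. Differentiation is a connection $F\to F\otimes K_X(D)$. For a proper nonzero term $F'$ of the Harder--Narasimhan filtration, it induces a bundle map $F'\to(F/F')\otimes K_X(D)$. This map is nonzero, since otherwise $F'$ would be a constant subspace invariant under $\rho$. By \eqref{e:degrees}, $\slope(K_X(D))\leq1$. So (H1) shows that the slopes of consecutive semistable factors of $F$ differ by at most $1$. Each of these slopes is therefore within $(R-1)/2\leq p/4$ of $\slope(F)$.
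\end{proof}

\section{The proof of non--fillability}\label{s:nonfill}

The theta series of degree $0$ shows that $\mu\geq0$ for the boundary of a negative definite four--manifold. A series of degree $2$ can improve this by one.

\begin{prop}\label{p:gap}
Let $Z$ be negative definite, with boundary $M$ and $H_1(Z;\Z)=0$. Suppose that the vectors $v\in\La^*$ with $|v|^2\leq1$ do not span $\La\otimes\R$. Then $\mu(M)\geq1$.
\end{prop}

\begin{proof}
Let $u\in\La\otimes\R$ be a unit vector orthogonal to all these $v$. The lattice of $Z'=Z\#\overline{\C\mathbb P}{}^2$ is $\La\oplus\Z$, and the polynomial $P(v,j)=\langle u,v\rangle^2-j^2$ is harmonic. Among the vectors of $\La^*\oplus\Z$ of length at most $1$, it is nonzero only on $(0,\pm1)$. Therefore $\Theta=\Theta_{Z',P}$ satisfies
\[
\Theta(\tau)=e^{\pi i\tau}\bigl(-2\delta_0+o(1)\bigr)\quad\text{as }\Ima\tau\to\infty.
\]
By Lemma~\ref{l:theta} and the identity $d\tau=z^{-2}dz$, the form $\Theta\,d\tau$ is an invariant holomorphic section of $E_M\otimes K_X(C+D)$. It vanishes to order exactly $w/2$ at every point of $C$. It thus defines a holomorphic map
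\[
L=K_X(C+D)^{-1}\otimes\mathcal O_X\bigl(\tfrac w2C\bigr)\longrightarrow E_M,
\]
whose image at $\infty$ is spanned by $\delta_0$. By \eqref{e:degrees}, $\deg L=m-m/2$, so $\slope(L)=1$. By~(H1) the fiber of $E_M^{\geq1}$ at $\infty$ contains $\delta_0$.
\end{proof}

To apply this we estimate dual vectors in linear plumbings. A \emph{chain} is a lattice $A$ with a basis $v_1,\dots,v_l$ such that $|v_j|^2=a_j\geq2$, $\langle v_j,v_{j+1}\rangle=-1$, and all other products vanish. Let $\eta\in A^*$ be the first vector of the dual basis. Then $\kappa=|\eta|^2$ lies in $(0,1)$, and $1/\kappa$ is the continued fraction $a_1-1/(a_2-\cdots)$.

\begin{lem}\label{l:chain}
Let $y\in A^*$ and put $\sigma=|\langle y,\eta\rangle|$.
\begin{enumerate}
\item[\rm(i)] If $\langle y,v_1\rangle\neq0$, then $|y|^2\geq\kappa$.
\item[\rm(ii)] Either $|y|^2\geq2\sigma$, or $|y|^2\geq\max(\kappa,2\sigma-\kappa)$.
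\end{enumerate}
\end{lem}

\begin{proof}
First, (i) implies (ii). We may assume $\langle y,\eta\rangle=\sigma$, so that $|y-\eta|^2=|y|^2-2\sigma+\kappa$. In particular $|y|^2\geq2\sigma-\kappa$. If $\langle y,v_1\rangle\neq0$, then (i) gives the second alternative. If $\langle y,v_1\rangle=0$, then (i) applied to $y-\eta$ gives the first.

We prove (i) by induction on $l$; the case $l=1$ is clear. Let $A',\eta',\kappa'$ refer to the chain $v_2,\dots,v_l$, and let $y'\in(A')^*$ be the orthogonal projection of $y$. The vector $v_1+\eta'$ is orthogonal to $A'$, and $|v_1+\eta'|^2=a_1-\kappa'=1/\kappa$. Hence
\[
|y|^2=|y'|^2+\kappa\bigl(\langle y,v_1\rangle+\langle y',\eta'\rangle\bigr)^2.
\]
Put $\sigma'=|\langle y',\eta'\rangle|$. If $\sigma'\geq1$, the Cauchy--Schwarz inequality gives $|y'|^2\geq1/\kappa'>\kappa$.

If $\sigma'<1$, the last term above is at least $\kappa(1-\sigma')^2$. So it suffices to show that $|y'|^2\geq\kappa\sigma'(2-\sigma')$. This is clear if $|y'|^2\geq2\sigma'$. Otherwise, (ii) for $A'$ gives $|y'|^2\geq h$, where $h=\max(\kappa',\sigma')<1$. Since $\kappa(2-\kappa')\leq1$, we have
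\[
\kappa\sigma'(2-\sigma')\leq\kappa h(2-h)\leq\kappa h(2-\kappa')\leq h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:seifert}]
Put $\kappa_i=1-r_i$, so that $-Y=Y(-2;\kappa_1,\kappa_2,\kappa_3)$. The conditions \eqref{e:special} become
\[
\varepsilon=2-\kappa_1-\kappa_2-\kappa_3>0,\qquad\kappa_i+\kappa_j>1\quad(i\neq j).
\]
Thus $-Y$ bounds a simply connected, negative definite, star--shaped plumbing. Its lattice $\La$ is generated by three mutually orthogonal chains $A_i$, with $|\eta_i|^2=\kappa_i$, and by a central vector $v_0$ with $|v_0|^2=2$. The projection of $v_0$ to $A_i\otimes\R$ is $-\eta_i$. By Proposition~\ref{p:gap}, the inequality $\mu(-Y)\geq1$ will follow if we show that
\[
x\in\La^*,\quad\langle x,v_0\rangle\neq0\quad\Longrightarrow\quad|x|^2>1.
\]

Let $y_i\in A_i^*$ be the projections of such an $x$, and put $\sigma_i=|\langle y_i,\eta_i\rangle|$. The vector $v_0+\sum\eta_i$ is orthogonal to the chains and has square length $\varepsilon$. Let $h$ be the absolute value of its product with $x$. Then $h\geq1-\sum\sigma_i$ and $h^2/\varepsilon\geq2h-\varepsilon$, so
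\begin{equation}\label{e:norm}
|x|^2=\sum_i|y_i|^2+\frac{h^2}{\varepsilon}\geq\sum_i\bigl(\kappa_i+|y_i|^2-2\sigma_i\bigr).
\end{equation}
By Lemma~\ref{l:chain}(ii) every summand on the right is nonnegative.

One of the two alternatives of Lemma~\ref{l:chain}(ii) holds for two distinct indices $i,j$. If it is the first, the right--hand side of \eqref{e:norm} is at least $\kappa_i+\kappa_j>1$. If it is the second, then $|x|^2\geq|y_i|^2+|y_j|^2\geq\kappa_i+\kappa_j>1$. This proves $\mu(-Y)\geq1$, and Theorem~\ref{t:mu}(c) gives $\mu(Y)\leq-1$.

Finally, let $M=Y_1\#\cdots\#Y_k\#\Sigma$. By Theorem~\ref{t:mu}, $\mu(M)\leq-\mu(-M)\leq d(\Sigma)-k<0$. So $S^3\leq M$ is impossible.
\end{proof}

\section{Cobordisms that cannot be reversed}\label{s:cob}

\begin{proof}[Proof of Theorem~\ref{t:strict}]
Let $W$ be a cobordism from $Y'$ to $Y$ with $b_2^+(W)=0$, and consider the equivariant endomorphism $\varphi=\Theta_W\Theta_V$ of $E_Y$. The coefficients of its characteristic polynomial are holomorphic functions on $X$, hence constant. By Corollary~\ref{c:map},
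\[
\varphi(\infty)f=f(0)\,g,
\]
where $g$ is a positive vector with $g(0)=1$. The characteristic polynomial is therefore $\lambda^{|G|-1}(\lambda-1)$. It follows that $\Pi=\varphi^{|G|}$ is an equivariant projection of $E_Y$ onto a line bundle $L$, and that $\Pi(\infty)=\varphi(\infty)$.

The fiber of $L$ at $\infty$ contains $g$, so $\mu(Y)\geq\slope(L)$. The transpose of $\Pi$ embeds $L^*$ in $E_{-Y}$, with fiber at $\infty$ spanned by $\delta_0$, so $\mu(-Y)\geq-\slope(L)$. By Theorem~\ref{t:mu}(c),
\[
\mu(Y)=-\mu(-Y)=\slope(L).
\]

We claim that the stabilizer of each point of $X$ acts trivially on the corresponding fiber of $L$. The matrix $\Pi(i)$ has nonnegative entries, so the fiber at $i$ is spanned by a function $f\neq0$ with nonnegative values. We have $\rho(S)f=\lambda f$ with $|\lambda|=1$. Evaluating at $0$ gives
\[
\lambda f(0)=|G|^{-1/2}\sum_xf(x)>0,
\]
so $\lambda=1$. The element $S^2$ acts on $L$ by a constant sign, which must then be $+1$. At $\infty$, the element $U$ preserves the line through $g$ and the value $g(0)$, so it fixes $g$. At the cusp $1$, the element $US$ acts trivially by \eqref{e:frame}. Up to conjugacy these are all the stabilizers, and the claim follows.

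Consequently $L$ is the pull--back of a line bundle on $X/\Ga_\theta$. Its degree is a multiple of $m$, so $\slope(L)\in2\Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:trefoil}]
Choose $r'\in(r,s)$ whose numerator is coprime to that of $r$. Let $V$ be a negative definite $2$--handle cobordism from $S^3_r(K)$ to $S^3_{r'}(K)$. Then $H_1(V;\Z)$ is a quotient of the first homology of each end, so it vanishes. If $S^3_s(K)\leq S^3_r(K)$, then also $S^3_{r'}(K)\leq S^3_r(K)$, and Theorem~\ref{t:strict} gives $\mu(S^3_r(K))\in2\Z$.

For $0<r<4$ the manifold $Y_r=S^3_r(T)$ is $Y(-1;\frac12,\frac13,\frac1{6-r})$, which satisfies \eqref{e:special}. So $\mu(Y_r)\leq-1$.

The correction terms of $Y_2$ are $-\frac74$ and $-\frac14$. Let $\Sigma$ be the Poincar\'e sphere, oriented so that $d(\Sigma)=2$. Then $Y_2\#\Sigma$ and $-Y_2$ both have correction terms $\frac14$ and $\frac74$, so they have the same $\mu$. By Theorem~\ref{t:mu}(d) this says $\mu(Y_2)+2=-\mu(Y_2)$, that is, $\mu(Y_2)=-1$. For $2\leq r<4$, monotonicity now gives $\mu(Y_r)=-1$.
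\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:contact}]
(a) Let $W$ be the symplectic cobordism. For an $L$--space the map $\widehat{HF}\to HF^+$ is injective, so the contact class of $\xi_1$ in $HF^+(-Y_1)$ is nonzero. The isomorphisms of \cite{CGH,Ta} identify $HF^+$ with the ``to'' version of monopole Floer homology and match the contact classes. Echeverria \cite{Ec} proved that the monopole map of $W$, viewed as a cobordism from $-Y_2$ to $-Y_1$ with its canonical $\Spin^c$ structure, sends the class of $\xi_2$ to the class of $\xi_1$.

Since $Y_2$ is an $L$--space, the class of $\xi_2$ comes from $\overline{HM}(-Y_2)$. A cobordism with $b_2^+>0$ induces the zero map on $\overline{HM}$ \cite[Proposition~3.5.2]{KM}. Hence $b_2^+(W)=0$.

(b) Start from the transverse trefoil of self--linking number $1$ in the standard $S^3$, and blow it up to a boundary torus with meridional characteristic foliation. Attach a collar $T^2\times[0,\phi_r]$, with contact form $\alpha=\cos\phi\,dx+\sin\phi\,dy$, on which the slope of the characteristic foliation decreases from $\infty$ to $r$. Here $0<\phi_r<\pi$. Call the result $(M,\alpha)$.

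Collapsing the circles of slope $r$ in $\partial M$ gives a contact structure $\xi_r$ on $S^3_r(T)$. By \cite{Co} this is contact $(r-1)$--surgery, with negative stabilizations, on the Legendrian trefoil with Thurston--Bennequin number $1$. Its invariant is nonzero for $r\geq2$; see \cite{LS2} and \cite[Theorem~1.2]{MT}.

Any two rational numbers are joined by a monotone path in the Farey graph, so we may assume that $r<s$ are Farey neighbors. The required cobordism is one of Gay's symplectic $2$--handles \cite{Ga}, which we describe as a symplectic cut. On $(0,\infty)\times M$ take $\omega=d(t\alpha)$. Over the collar the torus action has moment map $(t\cos\phi,t\sin\phi)$. Fix a point $p$ on the ray $\phi=\phi_r$, and let $H$ be the half--line from $p$ in the direction $\phi_s<\phi_r$. Delete the part lying over the sector between $H$ and the ray. Then collapse the circles of slope $r$ over the segment $(0,p]$, and the circles of slope $s$ over $H$. The corner at $p$ is convex and the two slopes generate $H_1(T^2;\Z)$, so the result is a smooth symplectic manifold. For small $t$ it agrees with the symplectization of $\xi_r$.

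The period of $t\alpha$ on circles of slope $s$ is constant along $H$. These circles are nonzero in $H_1(M;\Q)$. So there is a closed $1$--form $\beta$ on $M$, with constant coefficients on the collar, that has the same period. The primitive $t\alpha-\beta$ of $\omega$ then descends smoothly across the circles collapsed over $H$. On a level set with $t$ large it restricts to a positive contact form, since $\alpha-\beta/t$ is close to $\alpha$. This level set is therefore convex. Shrinking $p$ and $\beta$ linearly to zero and applying Gray's theorem identifies its contact structure with $\xi_s$.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

Since $\mu$ depends only on correction terms, Corollary~\ref{c:trefoil} extends to many other knots. Let $V_0\geq V_1\geq\cdots$ be the invariants of $K$ that appear in the surgery formula of Ni and Wu \cite{NW}, and suppose that $V_0=V_1+1$. For $r\leq3$ the formula involves only $V_0$ and $V_1$. It shows that the correction terms of $S^3_r(K)$ are those of $S^3_r(T)$ lowered by $2V_1$. Thus $\mu(S^3_r(K))=-1-2V_1$ for $2\leq r\leq3$. For these $r$ and every $s>r$, there is no negative definite cobordism from $S^3_s(K)$ to $S^3_r(K)$.

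The proofs of Theorems~\ref{t:mu}, \ref{t:seifert} and~\ref{t:strict} use no gauge theory beyond \eqref{e:cong}, \eqref{e:ineq} and the formal properties of $d$. So $\mu$ cannot exclude a cobordism whose lattice is compatible with all the inequalities \eqref{e:ineq}. Its advantage is that it treats lattices of all ranks at once, allows arbitrary torsion, and needs no auxiliary four--manifold in its definition.

The converse in Theorem~\ref{t:main}(1) is proved only for three singular fibers. With more fibers the short dual vectors of the plumbing lattice can span, and Proposition~\ref{p:gap} no longer applies. We do not know whether $\mu$ is negative on all the non--fillable manifolds of \cite{LL}. Nor do we know which rational numbers occur as values of $\mu$; all the values computed here are integers.

\end{document}
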